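\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\Hel}{\mathsf H}
\newcommand{\Mag}{\mathsf M}
\newcommand{\tv}[1]{\|#1\|_{\rm TV}}
\newcommand{\nvar}[1]{\|#1\|_{\rm var}}
\newcommand{\nloc}[1]{\|#1\|_{\rm loc}}
\newcommand{\nosc}[1]{\|#1\|_{\rm osc}}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\Var}{Var}

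\title{Exact relaxation rate and cutoff profile\\ for the $\varphi^4_2$ and $\varphi^4_3$ dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast the $\varphi^4$ SPDE in dimensions two and three forgets its initial condition, at every temperature above the critical one. On $\R^d$, the worst-case error at time $t$ is bounded above and below by constant multiples of $e^{-\Gamma t}$, where $\Gamma$ is the spectral gap. On a torus of side $2L$, and in a cube of that size in $\R^d$, the worst-case total variation distance to equilibrium is $\erf(\kappa L^{d/2}e^{-\Gamma t})+o(1)$ for a constant $\kappa\in(0,\infty)$. Thus there is cutoff with a bounded window and a Gaussian profile. The proof combines the known uniform log-Sobolev inequality with a local Girsanov coupling and two inductions over scales.
\end{abstract}

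\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $d\in\{2,3\}$, $\lambda>0$ and $\mu\in\R$. The $\varphi^4_d$ dynamics is defined by letting $\epsilon\to0$ in
\begin{equation}\label{e:SPDE}
\partial_t\varphi=\Delta\varphi-\lambda\varphi^3-(1+\mu-a_\epsilon(\lambda))\varphi+\sqrt2\,\xi_\epsilon .
\end{equation}
Here $\xi_\epsilon$ is space-time white noise $\xi$ mollified in space at scale $\epsilon$, and the counterterm $a_\epsilon(\lambda)$ depends neither on $\mu$ nor on the volume. We pose the equation on the torus $\T_L=[-L,L)^d$, $L\in\N$, with initial data in $C^{-\alpha}$ for $\alpha$ slightly above $(d-2)/2$. We also pose it on $\T_\infty=\R^d$, with data in a polynomially weighted version of this space. Write $P^L_t(\varphi)$ for the law at time $t$ started from $\varphi$, and $\nu_L$ for the $\varphi^4$ measure on $\T_L$. The critical point is
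\[
\mu_c(\lambda)=\inf\Big\{\mu:\ \sup_L|\T_L|^{-1}\,\nu_L\big[(\varphi,1)^2\big]<\infty\Big\}.
\]

For $\mu>\mu_c(\lambda)$ the measures $\nu_L$ satisfy a log-Sobolev inequality with a constant $\gamma>0$ independent of $L$ \cite{BD}. From it, Bauerschmidt, Dagallier and Weber \cite{BDW} deduced that the dynamics on $\R^2$ has a unique invariant measure $\nu$, and that
\[
\big|\E[e^{i(f,\varphi_t)}]-\nu[e^{i(f,\varphi)}]\big|\lesssim(1+\|\varphi_0\|^4)\,e^{-\gamma t(1+o(1))}.
\]
Peroni and Weber \cite{PW} treated $d=3$, with $\mu_c$ defined through the lattice approximations. They obtained the bound $C_{f,p}(1+t)^pe^{-\gamma t}$ for every $p>3/2$, uniformly in $\varphi_0$. Our aim is to find the true size of the error.

\begin{theorem}\label{thm:rate}
Let $d\in\{2,3\}$, $\lambda>0$ and $\mu>\mu_c(\lambda)$. The dynamics on $\R^d$ has a unique invariant measure $\nu$, and its spectral gap $\Gamma$ in $L^2(\nu)$ lies in $[\gamma,\infty)$. There is $C$ such that, for all $t\geq1$, all $f\in C_c^\infty(\R^d)$ and any two solutions $\varphi,\varphi'$ with the same noise,
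\begin{align}
\E\big|(f,\varphi_t-\varphi'_t)\big|&\leq C\|f\|_{L^1}e^{-\Gamma t},\label{e:sync}\\
\sup_{\varphi_0}\big|\E[e^{i(f,\varphi_t)}]-\nu[e^{i(f,\varphi)}]\big|&\leq C\|f\|_{L^1}e^{-\Gamma t}.\label{e:rate}
\end{align}
Both bounds are optimal up to the constant. If $f\geq0$, then $\sup_{\varphi_0}\E(f,\varphi_t)\geq C^{-1}\|f\|_{L^1}e^{-\Gamma t}$ for $t\geq1$. If $f$ is a small enough positive multiple of a nonzero nonnegative test function, then the left-hand side of \eqref{e:rate} is at least $c_fe^{-\Gamma t}$ for all large $t$, with $c_f>0$.
\end{theorem}

The second result concerns all observables in a large region at once. Set
\[
d_L(t)=\sup_\varphi\tv{P^L_t(\varphi)-\nu_L},\qquad
\tilde d_L(t)=\sup_\varphi\tv{P^\infty_t(\varphi)|_{\Lambda_L}-\nu|_{\Lambda_L}},
\]
where $\Lambda_L=(-L,L)^d$ and $\pi|_O$ is the law under $\pi$ of the field restricted to $O$.

\begin{theorem}\label{thm:profile}
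Under the same assumptions there is $\kappa=\kappa(d,\lambda,\mu)\in(0,\infty)$ such that
\[
\lim_{L\to\infty}\ \sup_{t\geq0}\big|d_L(t)-\erf(\kappa L^{d/2}e^{-\Gamma t})\big|=0,
\]
and the same holds for $\tilde d_L$. In particular, for $\delta\in(0,1)$, the $\delta$-mixing time on $\T_L$ is
\[
\frac d{2\Gamma}\log L+\frac1\Gamma\log\frac{\kappa}{\erf^{-1}(\delta)}+o(1).
\]
\end{theorem}

The Holley--Stroock method \cite{HoS}, used in \cite{BDW,PW}, compares the dynamics with that on a torus and loses a power of the side of that torus. We remove the loss with four ingredients:
\begin{enumerate}\parskip=0pt
\item[(1)] a propagation speed estimate in total variation, uniform in the initial condition;
\item[(2)] relaxation at rate $\Gamma$ up to polynomial factors;
\item[(3)] an approximation of the transition kernel by an average of kernels, each of which reads the initial condition only on a sparse set;
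\item[(4)] a compactness property of the observables that decay at rate $\Gamma$.
\end{enumerate}
By (1)--(3), a large torus is almost exactly as far from equilibrium as a product of smaller ones. An induction from small to large scales then shows that the prefactor of $L^{d/2}e^{-\Gamma t}$ converges. Ingredient (4), proved by an induction from large to small scales, shows that the limit is not zero.

The closest lattice results concern the Ising model. Holley \cite{Hol} identified the exponential decay rate of the magnetisation with the spectral gap. Lubetzky and Sly proved cutoff \cite{LS1}, and later a bounded window \cite{LS2}. The use of hypercontractivity in (2) and the idea of a sparse set in (3) come from \cite{LS1}. There the sparse set arises because coupled spins coalesce. Solutions of \eqref{e:SPDE} with the same noise merely approach each other, so we obtain the set by decomposing a Girsanov density. The error function is the familiar profile of product chains, see \cite{BLY}. Ingredient (4) plays the role of the one-particle subspace that Minlos \cite{Min} constructed at very high temperature.

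On the SPDE side we use the local a priori bounds of \cite{MoW}, order preservation as in \cite{GT}, and the exponential transformation of \cite{JP}. Our steering argument is a coupling by change of measure in the spirit of \cite{ATW}, and is related to the time-shifted Girsanov method of \cite{MRS,BDW}. The idea of proving spatial mixing with a tilted dynamics is taken from \cite{DHYZ}, where exponential synchronisation on $\R^3$ is proved at weak coupling.

We do not compute $\Gamma$ or $\kappa$, we do not identify the initial conditions that attain the profile, and we make no claim for $\mu\leq\mu_c(\lambda)$.

\section{Preliminaries on the SPDE}

\subsection{Notation}

Constants $c,C>0$ may change from line to line. They depend on $d,\lambda,\mu$ and on parameters declared to be fixed, but never on initial conditions. Scale parameters such as $L,\ell,w,M$ are assumed to be sufficiently large. Distances are measured in the supremum norm, and $O^r$ is the open $r$-neighbourhood of $O$. The norm of the H\"older--Besov space $C^a$ is $\|\cdot\|_{C^a}$.

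We use $\tv{\pi-\pi'}=\sup_A|\pi(A)-\pi'(A)|$ and the Hellinger distance, given by $\Hel(\pi,\pi')^2=\int(\sqrt{d\pi}-\sqrt{d\pi'})^2$. Recall that $\tv{\pi-\pi'}\leq\Hel(\pi,\pi')\leq(2\tv{\pi-\pi'})^{1/2}$. The square $\Hel^2$ is jointly convex and decreases under Markov kernels, and $1-\Hel^2/2$ is multiplicative over products. For a probability density $g$ close to $1$,
\begin{equation}\label{e:HL2}
\Hel(g\pi,\pi)=\tfrac12\|g-1\|_{L^2(\pi)}\big(1+O(\|g-1\|_\infty)\big).
\end{equation}

\subsection{Stochastic objects and local a priori bounds}

Let $\cL=\partial_t-\Delta$, and extend the noise to negative times. Let $\mathsf K$ be the heat kernel, smoothly truncated to $[0,1]\times\Lambda_1$, so that $\cL\mathsf K=\delta+\mathsf K'$ with $\mathsf K'$ smooth. The mollifier has compact support. Put
\[
Z=\sqrt2\,\mathsf K*\xi_\epsilon,\qquad Y_2=\mathsf K*\wick{Z^2},\qquad Y_3=\mathsf K*\wick{Z^3}.
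\]
We take $a_\epsilon(\lambda)=3\lambda C^{(1)}-9\lambda^2C^{(2)}$ with $C^{(1)}=\E Z^2$ and $C^{(2)}=\E|\nabla Y_2|^2$. Other standard choices shift $\mu$ and $\mu_c$ by the same constant.

As $\epsilon\to0$, the fields $Z$, $ZY_3$ and $|\nabla Y_2|^2-C^{(2)}$ converge in probability, locally, as continuous functions of time with values in $C^{-\alpha}$. The field $Y_3$ converges locally uniformly, and $Y_2$ converges locally in the parabolic space $C^{9/10}$. See \cite{MWX,JP}, and \cite{MW2} for $d=2$.

Let $\cZ(t,x)$ be $2$ plus the sum of the norms, on $[t-4,t]\times(x+\Lambda_4)$, of these fields, of the remaining trees used in \cite{MoW}, and of the smooth terms produced by $\mathsf K'$. Then $\cZ$ is stationary and adapted, and $\cZ(t,x)$ depends only on the noise in $x+\Lambda_{20}$. All these objects lie in a fixed finite Wiener chaos. Hence, uniformly in $L$,
\begin{equation}\label{e:tail}
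\P\Big[\sup_{[0,1]\times\Lambda_1}\cZ>M\Big]\leq e^{-M^c}.
\end{equation}

\begin{theorem}[{\cite{MoW}}]\label{thm:apriori}
There are $\alpha'\in(\alpha,1)$ and $C$, independent of $\epsilon$, with the following property. If $\varphi=Z+v$ solves \eqref{e:SPDE} in $(0,t]\times(x+\Lambda_2)$ and $R=C(t^{-1/2}+\cZ(t,x)^C)$, then on $x+\Lambda_1$
\[
|v_t|\leq R,\qquad\|v_t+\lambda Y_3(t)\|_{C^{\alpha'}}\leq R^{1+\alpha'}.
\]
\end{theorem}

The first bound is the main theorem of \cite{MoW}. The second is the interior Schauder estimate established in its proof, applied at scale $1/R$. See also \cite[Appendix~A]{DHYZ}, which allows lower order terms, and \cite[Appendix~C]{BDW} for $d=2$. No assumption is made on initial or boundary values.

\subsection{Markov process and log-Sobolev inequality}

A cylinder function is a function of finitely many variables $(f_i,\varphi)$, $f_i\in C_c^\infty$, which is smooth and bounded with bounded derivatives.

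\begin{theorem}\label{thm:markov}
\begin{enumerate}\parskip=0pt
\item[(i)] For $L<\infty$, the solutions of \eqref{e:SPDE} with mollified initial data converge in probability, locally uniformly in time, to a Markov process $\Phi_t(\varphi_0)$ which is continuous in $\varphi_0$. The dynamics on $\R^d$ is the limit in probability of the dynamics on tori. The family $(\nu_L)$ is tight, and its limit points are invariant.
\item[(ii)] Let $L<\infty$ and let $V$ be a cylinder function. If the $L^2$ gradient $\nabla V(\varphi)$ is added to the right-hand side of \eqref{e:SPDE}, the solutions still converge, and the limit has an invariant measure proportional to $e^V\nu_L$.
\end{enumerate}
\end{theorem}

For $d=3$ see \cite[Theorems~2.2, 2.4 and~2.5]{DHYZ}, which build on \cite{Hai,MW3,HS}, and \cite[Theorem~1.7 and Lemma~1.8]{PW}. For $d=2$, (i) is in \cite{DD,MW2,BDW}, and (ii) follows from the same finite-dimensional approximation that proves the invariance of $\nu_L$.

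\begin{theorem}[{\cite{BD}}]\label{thm:hyper}
If $\mu>\mu_c(\lambda)$, there is $\gamma>0$ such that, for all large $L$, the semigroup $P^L_t$ is symmetric on $L^2(\nu_L)$ and
\[
\|P^L_tF\|_{L^q(\nu_L)}\leq\|F\|_{L^p(\nu_L)}\qquad\text{for }p>1,\quad 0<q-1\leq(p-1)e^{2\gamma t}.
\]
In particular its spectral gap satisfies $\Gamma_L\geq\gamma$.
\end{theorem}

Indeed, the log-Sobolev inequality of \cite{BD} holds for the lattice approximations, uniformly in small meshes and in $L$; see also \cite[Section~2.7]{BDW}. By Gross' theorem the stationary lattice dynamics satisfy $\E[F(\varphi_0)G(\varphi_t)]\leq\|F\|_p\|G\|_{q/(q-1)}$. This inequality and reversibility pass to the continuum limit \cite{HM}. From now on $\mu>\mu_c(\lambda)$. We use this assumption only through Theorem~\ref{thm:hyper}.

\subsection{Extremal solutions}

Let $L<\infty$. By the maximum principle for \eqref{e:SPDE}, $\Phi_t$ is order preserving. Using constant initial data $\pm a$, define
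\[
D_t=\lim_{a\to\infty}\big(\Phi_t(a)-\Phi_t(-a)\big),\qquad m_L(t)=\tfrac12\E D_t(0).
\]
These are finite for $t>0$ by Theorem~\ref{thm:apriori}. Comparing first smooth data and then using continuity, we get
\begin{equation}\label{e:sandwich}
|\Phi_t(\varphi)-\Phi_t(\varphi')|\leq D_t\qquad\text{for all }\varphi,\varphi'.
\end{equation}
Similarly, if $f\geq0$ and $\int f=1$, then $m_L(t)=\sup_\varphi\E(f,\Phi_t(\varphi))$, and the supremum is approached by constant data. By the Markov property, $m_L$ is nonincreasing.

\section{Main argument}

We state the four ingredients and deduce the main theorems from them. The ingredients are proved in Sections~\ref{sec:prop}--\ref{sec:lower}, in order. In the first two statements, $w\leq\ell\leq L$ with $\ell<\infty$, and $O\subset\T_\ell$ is open. If $L>\ell$ we assume that $O^w\subset\Lambda_\ell$, so that $O^w$ is also a subset of $\T_L$.

\begin{theorem}[Propagation speed estimate]\label{thm:prop}
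Let $2\leq t\leq w^c$ and $L\leq\infty$.
\begin{enumerate}\parskip=0pt
\item[(i)] If $\varphi=\varphi'$ on $O^w$, then $\tv{P^\ell_t(\varphi)|_O-P^L_t(\varphi')|_O}\leq\ell^Ce^{-w^c}$.
\item[(ii)] If the open sets $O_1,\dots,O_n\subset\T_\ell$ have mutual distances at least $w$, then
\[
\tv{P^\ell_t(\varphi)|_{\bigcup_iO_i}-\textstyle\bigotimes_iP^\ell_t(\varphi)|_{O_i}}\leq\ell^Ce^{-w^c}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Relaxation up to polynomial factors]\label{thm:crude}
The invariant measure $\nu$ on $\R^d$ is unique, its spectral gap $\Gamma$ is finite, and $m(t)=\lim_Lm_L(t)$ exists for $t\geq1$. There is $K_0$ such that the following hold for $L<\infty$.
\begin{enumerate}\parskip=0pt
\item[(i)] We have $|\Gamma_L-\Gamma|\leq L^{-c}$, and $|m_L(t)-m(t)|\leq e^{-L^c}$ for $1\leq t\leq L^c$. For $t\geq2$, $t^{-C}\leq e^{\Gamma t}m(t)\leq t^C$.
\item[(ii)] For $t\geq K_0\log L$ and every $\varphi$ there is a probability density $g$, depending measurably on $\varphi$, such that
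\[
\tv{P^L_t(\varphi)-g\nu_L}\leq e^{-L^c},\qquad\|g-1\|_\infty\leq L^Ce^{-\Gamma_Lt}\leq L^{-d}.
\]
\item[(iii)] If the probability density $G$ depends only on the field outside the closure of $O^w$, then $\tv{(G\nu_L)|_O-\nu_\ell|_O}\leq\ell^Ce^{-w^c}$. For $G=1$ this also holds with $\nu$ in place of $\nu_L$.
\end{enumerate}
\end{theorem}

Part (iii) is uniform in $G$. It therefore bounds, almost surely, the distance between $\nu_L|_O$ and the conditional law in $O$ given the field outside the closure of $O^w$. For functions $F,U$ of the field on $\T_L$, write
\[
\bar F(\varphi)=\int_{\T_L}F(\varphi(\cdot+x))\,dx,\qquad\nvar U^2=|\T_L|^{-1}\Var_{\nu_L}(U).
\]
Part (iii) and the covariance inequality for uniformly mixing $\sigma$-algebras give
\begin{equation}\label{e:varlocal}
\nvar{\bar F}\leq CR^{d/2}\|F\|_{L^2(\nu_L)}\qquad\text{if $F$ depends only on }\varphi|_{\Lambda_R},\ R\geq1.
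\end{equation}
In particular the magnetisation $\Mag(\varphi)=(\varphi,1)$ satisfies $\nvar\Mag\leq C$.

In the rest of this section, and in Sections~\ref{sec:sparse}--\ref{sec:lower}, we take
\[
w=\exp\big((\log L)^{1/4}\big),\qquad s=(\log L)^{1/2}.
\]
A quantity is \emph{negligible} if it is $O(L^{-N})$ for every $N$. We write $\approx$ for equality up to a negligible error, measured in total variation for measures. A set is \emph{sparse} if it is a union of open sets, called clusters, with diameters at most $w^2$ and mutual distances at least $w$.

\begin{theorem}[Sparse dependence]\label{thm:sparse}
There are a random sparse set $S_\omega\subset\T_L$ and a random Markov kernel $\mathcal K_\omega$ such that $\mathcal K_\omega(\varphi)$ depends only on $\varphi|_{S_\omega}$ and $P^L_s(\varphi)\approx\E_\omega\mathcal K_\omega(\varphi)$, uniformly in $\varphi$.
\end{theorem}

By convexity it follows that, for all probability measures $\pi,\pi'$ and up to a negligible error,
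\begin{equation}\label{e:reduce}
\Hel(\pi P^L_s,\pi'P^L_s)\leq\sup_{S\text{ sparse}}\Hel(\pi|_S,\pi'|_S).
\end{equation}

\begin{theorem}[Lower bound]\label{thm:lower}
For $t\geq1$, $m(t)\geq ce^{-\Gamma t}$.
\end{theorem}

Theorem~\ref{thm:lower} is not used before Section~\ref{sec:conclusion}, and its proof relies on Corollary~\ref{cor:beta}.

\subsection{Reduction to independent cells}

Let $h_L(t)=\sup_\varphi\Hel(P^L_t(\varphi),\nu_L)$.

\begin{lemma}\label{lem:first}
Fix $K$ and let $K^{-1}\log L\leq t\leq K\log L$. If $O$ has diameter at most $3w^2$, then $\Hel(P^L_t(\varphi)|_O,\nu_L|_O)\leq L^{o(1)}e^{-\Gamma t}$. Moreover, $h_L(t)\leq L^{d/2+o(1)}e^{-\Gamma t}$.
\end{lemma}

\begin{proof}
By Theorems~\ref{thm:prop}(i) and~\ref{thm:crude}(iii), both marginals can be computed on $\T_\ell$ with $\ell=\lceil4w^2\rceil=L^{o(1)}$, up to negligible errors. Theorem~\ref{thm:crude}(ii) applies there, and $|\Gamma_\ell-\Gamma|t\to0$. This gives the first bound.

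On a sparse set, $P^L_{t-s}(\varphi)$ and $\nu_L$ are products over the clusters up to negligible errors. There are at most $CL^d$ clusters and $e^{\Gamma s}=L^{o(1)}$. The second bound thus follows from the first and \eqref{e:reduce}.
\end{proof}

Now fix $K$ and assume that
\begin{equation}\label{e:regime}
L^{1/K}\leq\ell\leq L^{1/2},\qquad2K_0\log\ell\leq t\leq K\log L,\qquad\varepsilon:=L^{d/2}e^{-\Gamma t}\leq K.
\end{equation}
Put $r=\ell^{1/4}$ and $n=\lfloor L/(\ell+r)\rfloor^d$. Let the \emph{cells} $Q_1,\dots,Q_n$ be translates of $\Lambda_\ell$ whose $r$-neighbourhoods are disjoint and lie in $\Lambda_L$. Set $Q=\bigcup_iQ_i$ and $\nu^\otimes=\bigotimes_i\nu_L|_{Q_i}$. By Theorem~\ref{thm:crude}(iii),
\begin{equation}\label{e:nuprod}
\tv{\nu_L|_Q-\nu^\otimes}\leq e^{-r^c}.
\end{equation}
Let $\pi$ be $P^L_t(\varphi)$ or $P^L_{t-s}(\varphi)$. Use Theorem~\ref{thm:prop} to separate the cells and move each of them to $\T_{2\ell}$, and apply Theorem~\ref{thm:crude} and Lemma~\ref{lem:first} there. This gives probability densities $f_i$ on the cells with
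\begin{equation}\label{e:cells}
\pi|_Q\approx\bigotimes_if_i\,\nu_L|_{Q_i},\qquad\|f_i-1\|_\infty\leq\ell^{-1},\qquad\sum_i\|f_i-1\|_{L^2}^2\leq L^{o(1)}\varepsilon^2 .
\end{equation}
The next result says that the corridors between the cells carry almost no further information.

\begin{proposition}\label{prop:cells}
Assume \eqref{e:regime}. For every $\varphi$ there is a probability density $G$, depending only on the field in $Q$, such that $\Hel(P^L_t(\varphi),G\nu_L)\leq L^{-c}\varepsilon$. Consequently, restricting $P^L_t(\varphi)$ and $\nu_L$ to $Q$ changes their Hellinger and total variation distances by at most $2L^{-c}\varepsilon$.
\end{proposition}

\begin{proof}
\emph{Step 1: a comparison measure.} Let $\pi=P^L_{t-s}(\varphi)$, with $f_i$ as in \eqref{e:cells}. For integers $0\leq k\leq r$, let $Q_{i,k}$ be the cube concentric with $Q_i$ of half side $\ell-kr$. Let $f_{i,k}$ be the conditional expectation of $f_i$ under $\nu_L$ given the field in $Q_{i,k}$. Martingale increments are orthogonal, so there is $k_i\geq1$ with
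\begin{equation}\label{e:pigeon}
\|f_{i,k_i-1}-f_{i,k_i}\|_{L^2}^2\leq2r^{-1}\|f_i-1\|_{L^2}^2 .
\end{equation}
Let $F_0=\prod_if_{i,k_i}$ and $A=r^{c'}$, where $c'>0$ is smaller than the exponents $c$ in \eqref{e:nuprod} and Theorem~\ref{thm:prop}. By \eqref{e:cells},
\[
\nu^\otimes[F_0\mathbf 1_{F_0>e^A}]\leq e^{-A}\nu^\otimes[F_0^2]\leq\exp(-A+L^{o(1)}).
\]
Let $F$ be $F_0\wedge e^A$ normalised in $L^1(\nu_L)$, and set $\tilde\pi=F\nu_L$. By \eqref{e:nuprod}, we have $F\leq2e^A$ and $\tilde\pi|_Q\approx F_0\nu^\otimes$.

\emph{Step 2: comparison on a sparse set $S$.} Let $S_{\rm in}$ be the union of the clusters contained in some $Q_{i,k_i-1}$, and call the other clusters outer. An outer cluster has distance at least $r/2$ from every $Q_{i,k_i}$. Hence there are at most $CL^d(r^2/\ell+\ell/L)\leq CL^d\ell^{-1/2}$ of them.

For an outer cluster $\sigma$, both $F$ and the field in the other clusters are measurable outside the closure of $\sigma^{w/2}$. So Theorem~\ref{thm:crude}(iii) lets us split off the outer clusters under $\tilde\pi$, one at a time. Together with Theorem~\ref{thm:prop}(ii) this gives
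\[
\tilde\pi|_S\approx\tilde\pi|_{S_{\rm in}}\otimes\bigotimes_{\sigma\text{ outer}}\nu_L|_\sigma,\qquad
\pi|_S\approx\pi|_{S_{\rm in}}\otimes\bigotimes_{\sigma\text{ outer}}\pi|_\sigma .
\]
Enlarge $S_{\rm in}$ to $\bigcup_iQ_{i,k_i-1}$ and use \eqref{e:pigeon} there. Use Lemma~\ref{lem:first} on the outer clusters. We obtain
\[
\Hel(\pi|_S,\tilde\pi|_S)^2\leq L^{o(1)}\varepsilon^2(r^{-1}+\ell^{-1/2}).
\]
By \eqref{e:reduce}, $\Hel(P^L_t(\varphi),\tilde\pi P^L_s)\leq L^{-c}\varepsilon$.

\emph{Step 3: reversibility.} The measure $\tilde\pi P^L_s$ has density $P^L_sF$. Let $\chi$ be smooth, supported in $Q$, and equal to $1$ within distance $r/2$ of $\bigcup_iQ_{i,k_i}$. By Theorem~\ref{thm:prop}(i), for all $\psi$,
\[
|P^L_sF(\psi)-P^L_sF(\chi\psi)|\leq2e^AL^Ce^{-(r/2)^c},
\]
which is negligible. Take for $G$ the normalisation of $\psi\mapsto P^L_sF(\chi\psi)$. The last assertion follows because restriction to $Q$ does not change the distances between $G\nu_L$ and $\nu_L$.
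\end{proof}

\subsection{Convergence of the prefactor}

Define
\[
\beta_L(t)=L^{-d/2}e^{\Gamma t}h_L(t),\qquad
\tilde\beta_\ell(t)=\ell^{-d/2}e^{\Gamma t}\sup_\varphi\Hel\big(P^{2\ell}_t(\varphi)|_{\Lambda_\ell},\nu_{2\ell}|_{\Lambda_\ell}\big).
\]
Assume \eqref{e:regime} and let $\Hel_i(\varphi)=\Hel(P^L_t(\varphi)|_{Q_i},\nu_L|_{Q_i})$. By Theorem~\ref{thm:prop}(i), $\Hel_i$ depends on $\varphi$ only through its restriction to $Q_i^{r/2}$, up to a negligible error. Using smooth cutoffs, these restrictions can be chosen independently of each other. Thus
\begin{equation}\label{e:sumH}
\sup_\varphi\sum_i\Hel_i(\varphi)^2\approx n\ell^de^{-2\Gamma t}\tilde\beta_\ell(t)^2=(1+O(L^{-c}))\,\varepsilon^2\tilde\beta_\ell(t)^2 .
\end{equation}

\begin{corollary}\label{cor:beta}
There is $\beta\in[0,\infty)$ such that, for every fixed $K$, $\beta_L(t)\to\beta$ and $\tilde\beta_\ell(t)\to\beta$ as $L\to\infty$, uniformly in $K_0\log L\leq t\leq K\log L$ and $L^{1/K}\leq\ell\leq L^{1/2}$.

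For such $t$, let $U$ have second moments at most $L^K$ under $P^L_t(\varphi)$ and $\nu_L$. Then, up to a negligible error,
\begin{equation}\label{e:sharpL2}
|\T_L|^{-1}\big|P^L_tU(\varphi)-\nu_L[U]\big|\leq C\beta_L(t)e^{-\Gamma t}\nvar U .
\end{equation}
\end{corollary}

\begin{proof}
In this range \eqref{e:regime} holds with $\varepsilon\leq2/L$, and $\tilde\beta_\ell(t)\leq L^{o(1)}$ by Lemma~\ref{lem:first}. Proposition~\ref{prop:cells}, \eqref{e:sumH} and the multiplicativity of $1-\Hel^2/2$ give
\begin{equation}\label{e:scale}
\beta_L(t)=\tilde\beta_\ell(t)+O(L^{-c}).
\end{equation}
Let $g$ be as in Theorem~\ref{thm:crude}(ii), and let $t\leq t'\leq2t$. Then $P^L_{t'}(\varphi)\approx(P^L_{t'-t}g)\nu_L$. The spectral gap, \eqref{e:HL2} and Theorem~\ref{thm:crude}(i) yield
\[
\beta_L(t')\leq(1+L^{-c})\beta_L(t)+L^{-c}.
\]
Put $L(t)=\lfloor e^{t/K_0}\rfloor$ and $\beta(t)=\beta_{L(t)}(t)$. Apply \eqref{e:scale} at time $t'$ to the tori $L(t)$ and $L(t')$, with a common $\ell$. We find
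\[
\beta(t')\leq(1+e^{-ct})\beta(t)+e^{-ct},\qquad t\leq t'\leq2t.
\]
The errors are summable along $t,2t,4t,\dots$, so $\limsup\beta(t)\leq\liminf\beta(t)<\infty$. Another use of \eqref{e:scale} extends the convergence to the stated range. Finally, \eqref{e:sharpL2} is the Cauchy--Schwarz inequality for $\nu_L[(g-1)U]$, combined with \eqref{e:HL2}.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Apply \eqref{e:sharpL2} with $L=L(t)$ and $U=\Mag$. Together with Theorems~\ref{thm:crude}(i) and~\ref{thm:lower}, this gives
\begin{equation}\label{e:twosided}
c\leq e^{\Gamma t}m(t)\leq C\beta+o(1)\qquad(t\to\infty).
\end{equation}
Letting $L\to\infty$ in \eqref{e:sandwich} gives \eqref{e:sync}, and taking $\varphi'$ stationary gives \eqref{e:rate}. For $f\geq0$ we have $\sup_{\varphi_0}\E(f,\varphi_t)=m(t)\|f\|_{L^1}$. The limits $a\to\infty$ and $L\to\infty$ can be exchanged here because Lemma~\ref{lem:local} below is uniform in the initial condition.

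For the last claim, fix $f\geq0$, $f\neq0$, and let $F=\delta(f,\varphi)-\sin(\delta(f,\varphi))$. It is odd, and $\nvar{\bar F}\leq C_f\delta^3$ by \eqref{e:varlocal}. For constant initial data, \eqref{e:sharpL2} with $U=\bar F$ and Lemma~\ref{lem:local} give $|\E F(\varphi_t)|\leq(C_f\delta^3+o(1))e^{-\Gamma t}$. Hence
\[
\sup_{\varphi_0}\E\sin(\delta(f,\varphi_t))\geq\big(c\delta\|f\|_{L^1}-C_f\delta^3-o(1)\big)e^{-\Gamma t}.
\]
The same observable has mean zero under $\nu$. Choose $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
By \eqref{e:twosided}, $\beta>0$. Since $d_L$ and $\tilde d_L$ are nonincreasing, it suffices to treat a fixed value of $\varepsilon=L^{d/2}e^{-\Gamma t}\in(0,\infty)$. Take $\ell=\lfloor L^\delta\rfloor$, with $\delta$ so small that \eqref{e:regime} holds for some $K$. Corollary~\ref{cor:beta}, applied on $\T_{\ell^2}$, gives $\tilde\beta_\ell(t)\to\beta$.

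By Proposition~\ref{prop:cells}, \eqref{e:nuprod} and \eqref{e:cells},
\[
\tv{P^L_t(\varphi)-\nu_L}=\nu^\otimes\Big[\Big(1-\prod_if_i\Big)_+\Big]+o(1).
\]
Under $\nu^\otimes$ the variables $f_i-1$ are independent, centred and uniformly small. Along any sequence with $\sum_i\|f_i-1\|_{L^2}^2\to\sigma^2$, Lindeberg's theorem shows that $\sum_i\log f_i$ converges in law to $N(-\sigma^2/2,\sigma^2)$. The last display then tends to $\erf(\sigma/\sqrt8)$. By \eqref{e:HL2} and \eqref{e:sumH}, the largest possible value of $\sigma$ is $2\beta\varepsilon$, and it is attained. This proves the claim for $d_L$, with $\kappa=\beta/\sqrt2$.

By Theorems~\ref{thm:prop}(i) and~\ref{thm:crude}(iii), $\tilde d_L(t)\leq d_{L'}(t)+o(1)$ for $L'=L+\lceil\sqrt L\rceil$. The same theorems show that the marginals on $Q\subset\Lambda_L$ agree on $\R^d$ and on $\T_L$, up to negligible errors. This gives the matching lower bound.
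\end{proof}

\section{Propagation speed estimate}\label{sec:prop}

Pathwise estimates are proved for $\epsilon>0$, where solutions are classical, with constants independent of $\epsilon$. They pass to the limit along a subsequence on which the solutions and the stochastic objects converge almost surely.

\subsection{The equation for the difference of two solutions}

Given $M$, let $\tilde Y$ be a space-time mollification of $Y_2$ at parabolic scale $M^{-2}$ that uses only the past. Set $X=-3\lambda(Y_2-\tilde Y)$. Suppose that $\varphi=Z+v$ and $\varphi'=Z+v'$ solve \eqref{e:SPDE} with the same noise in a neighbourhood of the region considered. Elsewhere they may have different noises or drifts, and they may live on different tori. By the chain rule, $E=e^{-X}(\varphi'-\varphi)$ solves
\begin{equation}\label{e:diff}
\cN(E):=\cL E-b\cdot\nabla E-p(E)=0,
\end{equation}
where $b=2\nabla X$ and
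\begin{align*}
p(E)&=\big(q_0-3\lambda(2Zv+v^2)\big)E-3\lambda e^X\varphi E^2-\lambda e^{2X}E^3,\\
q_0&=\big(|\nabla X|^2-9\lambda^2C^{(2)}\big)-\big(\cL X+3\lambda\wick{Z^2}\big)-1-\mu .
\end{align*}
An additional force $f$ in the equation for $\varphi'$ changes the right-hand side of \eqref{e:diff} to $e^{-X}f$. We can also regard \eqref{e:diff} as a linear equation, since
\[
p(E)=qE,\qquad q=q_0-3\lambda Z(v+v')-\lambda(v^2+vv'+v'^2).
\]

Where $\cZ\leq M$, we have $|X|\leq C$, and the local norms of $X$ in $C^{9/10}$, of $b$ in $C^{-1/10}$ and of $q_0$ in $C^{-3/5}$ are at most $M^C$. Write $Zv=Z(v+\lambda Y_3)-\lambda ZY_3$. Theorem~\ref{thm:apriori} then shows that, at times $t\geq1$, the three coefficients of $p$ have local $C^{-3/5}$ norms at most $M^C$. All coefficients converge as $\epsilon\to0$, and for $E\in C^{6/5}$ all products in \eqref{e:diff} are classical. We use the heat kernel bounds
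\begin{equation}\label{e:heat}
\|e^{t\Delta}f\|_{C^{6/5}}\leq Ct^{-9/10}\|f\|_{C^{-3/5}},\qquad\|e^{t\Delta}f\|_\infty\leq Ct^{-3/10}\|f\|_{C^{-3/5}}\qquad(t\leq1).
\end{equation}
They also hold when the norms carry the weight $e^{-\operatorname{dist}(\cdot,x)}$.

\begin{lemma}\label{lem:linear}
There is $C_0$ such that the following holds with $\varrho=\min\{\sqrt{t/2},M^{-C_0}\}$ and $R\geq10\varrho$. If $\cZ\leq M$ on the cylinders involved, then
\begin{align}
\|E_t\|_{C^{6/5}(x+\Lambda_\varrho)}&\leq\varrho^{-C}\int_{t-\varrho^2}^t\int_{x+\Lambda_{2\varrho}}|E|,\label{e:interior}\\
\sup_{[t,t+\varrho^2]}|E(\cdot,x)|&\leq C\sup_{[t-\varrho^2,t]\times(x+\Lambda_R)}|E|+C\varrho^{-1}e^{-R/\varrho}.\label{e:step}
\end{align}
\end{lemma}

\begin{proof}
Rescale space by $\varrho$ and time by $\varrho^2$. The new coefficients are the rescalings of $\varrho b$ and $\varrho^2q$. We claim that their local norms in $C^{-1/10}$ and $C^{-3/5}$ are bounded independently of $M$ and $t$. For $b$, $q_0$ and $ZY_3$, rescaling gains a positive power of $\varrho$, which absorbs $M^C$. By Theorem~\ref{thm:apriori}, $|v|\leq C/\varrho$, and the rescaling of $v+\lambda Y_3$ has $C^{\alpha'}$ norm at most $C/\varrho$. The same holds for $v'$. So the quadratic terms contribute at most $C$, and $Z(v+\lambda Y_3)$ contributes at most $CM\varrho^{1-\alpha}\leq C$.

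The right-hand side of the rescaled equation is thus bounded in $C^{-3/5}$ by $C\|E\|_{C^{23/20}}$. Take two nested cylinders whose parabolic boundaries are at distance $\delta$. A cutoff and the Schauder estimate bound the parabolic $C^{6/5}$ norm on the smaller one by $C\delta^{-C}$ times the $C^{23/20}$ norm on the larger one. Interpolate the latter norm between $C^{6/5}$ and $L^1$, and absorb the $C^{6/5}$ term by iterating over nested cylinders. This bounds the rescaled $C^{6/5}$ norm by $C$ times the average of $|E|$, which gives \eqref{e:interior}.

For \eqref{e:step}, multiply the rescaled solution by a cutoff that equals $1$ on $\Lambda_{R/\varrho-4}$ and vanishes outside $\Lambda_{R/\varrho-3}$. The product solves the same equation with a source supported where the cutoff varies. By the interior estimate, the source has $C^{-3/5}$ norm at most $C\sup|E|\leq C/\varrho$. By the same estimate, the $C^{6/5}$ norm at time $t$ is bounded by the first term in \eqref{e:step}. The weighted form of \eqref{e:heat} and Gronwall's lemma finish the proof.
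\end{proof}

The interior estimate also holds with $5/4$ in place of $6/5$. Hence, at positive times, $E$ converges in $C^{6/5}_{\rm loc}$ as $\epsilon\to0$, and the limit solves \eqref{e:diff}.

\begin{lemma}\label{lem:local}
Suppose that $\varphi,\varphi'$ solve the equation in $x+\Lambda_r$, and have the same noise and initial condition there. Let $r$ be large and $t\leq r^c$. If $\cZ\leq r^c$ on $[0,t]\times(x+\Lambda_{r/2})$, then $|\varphi_t-\varphi'_t|(x)\leq e^{-\sqrt r}$. Consequently, $\E|\varphi_t-\varphi'_t|(x)\leq e^{-r^c}$ for $1\leq t\leq r^c$.
\end{lemma}

\begin{proof}
Take $M=r^c$ and let $\mathfrak a(u,R)$ be the supremum of $|E|$ over $[0,u]\times(x+\Lambda_R)$. Let $\varrho(u)$ be the scale of Lemma~\ref{lem:linear} at time $u$. By \eqref{e:step},
\[
\mathfrak a(u+\varrho(u)^2,R-R')\leq C\,\mathfrak a(u,R)+C\varrho(u)^{-1}e^{-R'/\varrho(u)} .
\]
First use the times $u_k=2M^{-2C_0}(2/3)^k$, for which $u_k+\varrho(u_k)^2=u_{k-1}$. Take $R'_k=c'r\varrho(u_k)^{1/2}$, with $c'$ such that $\sum_kR'_k\leq r/8$. For fixed $\epsilon$ the coefficients are bounded and $E$ vanishes initially, so $\mathfrak a(u,r/3)=O(u^N)$ as $u\to0$ for every $N$. Thus $C^k\mathfrak a(u_k,r/3)\to0$, and
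\[
\mathfrak a(u_0,r/6)\leq\sum_{k\geq1}C^k\varrho(u_k)^{-1}\exp\big(-c'r\varrho(u_k)^{-1/2}\big)\leq e^{-c'r}.
\]
From $u_0$ we reach $t$ in $n\leq tM^{2C_0}+1\leq r^{1/4}$ steps, provided $c$ is small. Taking $R'=r/(8n)$ in each step gives
\[
|E_t(x)|\leq C^n\big(e^{-c'r}+M^{C_0}e^{-r^{3/4}/8}\big).
\]
This proves the first claim. The second follows from \eqref{e:tail} and Theorem~\ref{thm:apriori}.
\end{proof}

\subsection{Steering}

Let $L<\infty$ and $2\leq t\leq L$. Let $T$ be the first nonnegative time at which $\sup_x\cZ(\cdot,x)>M$. By \eqref{e:tail}, $\P[T<t]\leq L^Ce^{-M^c}$. Put $\tau=M^{-C_2}$, $t_0=t-\tau$ and $\theta_r=(t-r)/\tau$. For an adapted field $u$ let $\cE(u)=\exp(\int u\,\xi-\frac12\int u^2)$ be its Girsanov density.

\begin{lemma}\label{lem:steer}
Let $\varphi,\varphi'$ be solutions on $\T_L$ with the same noise, and let $J$ be an adapted field on $[t_0,t]$. Assume that, on $\{T>t_0\}$,
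\[
\Xi:=\|e^{-X}(\varphi'-\varphi)(t_0)\|_{C^{6/5}}+\sup_{t_0\leq r<T\wedge t}\big(\|J_r\|_{C^{6/5}}+\|\cN(J)_r\|_{C^{-3/5}}\big)\leq M^{C_1}.
\]
Let $C_2$ be large in terms of $C_1$. Then there is an adapted field $u$, vanishing outside $[t_0,T\wedge t)$, with $|u_r|\leq C\Xi\tau^{-1}\theta_r^{-3/10}$, and there is a random field $\psi_t$ such that:
\begin{enumerate}\parskip=0pt
\item[(i)] the law of $\psi_t$ under $\cE(u)\P$ is the law of $\varphi'_t$ under $\P$;
\item[(ii)] $\psi_t=\varphi_t+e^{X_t}J_t$ on $\{T\geq t\}$.
\end{enumerate}
If $J=0$, then $u$ is a function of the noise, of $\varphi$, and of the datum $e^{-X}(\varphi'-\varphi)(t_0)$. If two such data differ by at most $\eta$ in $C^{6/5}(x+\Lambda_R)$, the corresponding controls differ at $x$ by at most $C\tau^{-1}(\eta+M^{C_1}e^{-R})$.
\end{lemma}

\begin{proof}
On $[t_0,T\wedge t)$ we solve
\begin{equation}\label{e:y}
\cL y=b\cdot\nabla y+\frac{p(J+\theta y)-p(J)}\theta-\frac{\cN(J)}\theta,\qquad
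y_{t_0}=e^{-X}(\varphi'-\varphi)(t_0)-J_{t_0}.
\end{equation}
Use the norm $\sup_r\theta_r^{9/10}\|y_r\|_{C^{6/5}}$. On the ball of radius $C\Xi$, the first two terms on the right are Lipschitz from $C^{6/5}$ to $C^{-3/5}$ with constant $M^C$. Since $\theta$ decreases, \eqref{e:heat} shows that their Duhamel integral has Lipschitz constant $M^C\tau^{1/10}\leq1/2$. For the last term we use
\[
\int_{t_0}^r(r-r')^{-a}\theta_{r'}^{-1}\,dr'\leq C\tau^{1-a}\theta_r^{-a},\qquad a\in(0,1),
\]
with $a=9/10$. So \eqref{e:y} has an adapted solution in that ball. The same inequality with $a=3/10$ gives $\|y_r\|_\infty\leq C\Xi\theta_r^{-3/10}$. If $J=0$, no weight in time is needed, and the same contraction estimate with the spatial weight gives the stability claim.

By \eqref{e:y}, $E=J+\theta y$ satisfies $\cN(E)=-y/\tau$. Set $u=e^Xy/(\sqrt2\tau)$. Since $\int u^2$ is bounded by a deterministic constant, $\xi-u$ is a white noise under the equivalent measure $\cE(u)\P$. Let $\psi$ be the solution driven by $\xi-u$ with initial condition $\varphi'_0$. Then (i) holds.

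For $\epsilon>0$, the field $e^{-X}(\psi-\varphi)$ solves \eqref{e:diff} with right-hand side $-\sqrt2e^{-X}u_\epsilon$, where $u_\epsilon$ is the mollified control. By \eqref{e:heat}, this equation is locally well posed in $C^{6/5}$, with continuous dependence on data and coefficients. Letting $\epsilon\to0$ gives $\psi=\varphi+e^X(J+\theta y)$ on $[t_0,T\wedge t)$. Since $\theta y\to0$ uniformly as $r\to t$, (ii) follows by continuity.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $\varphi$ be a solution on $\T_L$ and let $2\leq t\leq L$. Let $O_1,\dots,O_n$ be open sets with mutual distances at least $10$. For each $i$, let $\varphi^i$ be an adapted process that solves the equation in $O_i^{30}$ with the same noise as $\varphi$. Then the laws of $(\varphi_t|_{O_i})_i$ and $(\varphi^i_t|_{O_i})_i$ have total variation distance at most
\[
L^C\sum_i\E\int_{t-1}^t\int_{O_i^3}|\varphi^i-\varphi|+e^{-L^c}.
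\]
\end{lemma}

\begin{proof}
Take $M=L$ and $\varphi'=\varphi$. Let $E_i=e^{-X}(\varphi^i-\varphi)$, and let $\chi_i$ be a cutoff with bounded derivatives, equal to $1$ on $O_i$ and supported in $O_i^1$. For $J=\sum_i\chi_iE_i$, the identity $\cN(E_i)=0$ gives
\[
\cN(J)=\sum_i\Big(\chi_ip(E_i)-p(\chi_iE_i)-2\nabla\chi_i\cdot\nabla E_i-(\Delta\chi_i+b\cdot\nabla\chi_i)E_i\Big).
\]
By \eqref{e:interior}, $\Xi$ is at most $L^C\sum_i\int_{t-1}^t\int_{O_i^3}|\varphi^i-\varphi|$. By \eqref{e:interior} and Theorem~\ref{thm:apriori}, it is also at most $L^C$. So Lemma~\ref{lem:steer} applies, and $\psi_t=\varphi^i_t$ on $O_i$ when $T\geq t$. The distance in question is therefore at most $\P[T<t]+\E(1-\cE(u))_+$. The last expectation is at most $C\,\E[(\int u^2)^{1/2}]$, by the Burkholder--Davis--Gundy inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prop}]
For (i) with $L<\infty$, couple the noises so that they agree on $O^w$. Apply Lemma~\ref{lem:smooth} on $\T_\ell$, and bound the difference by Lemma~\ref{lem:local}. The case $L=\infty$ follows from the weak lower semicontinuity of total variation.

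For (ii), let $\varphi^i$ start from $\varphi$, with a noise that equals $\xi$ on $O_i^{w/2}$ and is freshly sampled elsewhere. The $\varphi^i$ are independent, and the same two lemmas apply.
\end{proof}

\section{Relaxation up to polynomial factors}\label{sec:crude}

\begin{proof}[Proof of Theorem~\ref{thm:crude}]
\emph{Step 1: $\Gamma_L\leq C$.} Consider the stationary process and $f\geq0$ with $\int f=1$. For $t\geq1$, $(f,v_t)$ is bounded in $L^2$ uniformly in $f$ and $L$. The variance of $(f,Z_t)$ tends to infinity as $f$ concentrates. So there are $f$ and $\delta>0$, independent of $L$, such that $(f,\varphi_1)$ and $(f,\varphi_{1+\delta})$ have correlation at least $1/2$. Hence $e^{-\Gamma_L\delta}\geq1/2$.

\emph{Step 2: part (ii).} Apply Lemma~\ref{lem:steer} with $M=L$, $t=2$, $J=0$ and $\varphi'$ stationary. Since $\int u^2\leq L^C$, we have $\cE(u)\geq e^{-L^{C}}$, for a larger $C$, outside an event of probability $e^{-L}$. Thus, for every event $A$,
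\[
P^L_2(\varphi)(A)\leq e^{L^C}\nu_L(A)+e^{-L^c}.
\]
It follows that $P^L_2(\varphi)$ is within $e^{-L^c}$ of $g_0\nu_L$, for a probability density $g_0\leq e^{L^C}$. This density has $L^p$ norm at most $e$ for $p=1+L^{-C}$.

Use hypercontractivity for a time $C\log L$ to reach $L^2$, then the spectral gap, and then hypercontractivity again. With Step~1 we get, for $q=L$,
\[
\|P^L_{t-2}g_0-1\|_{L^q}\leq L^Ce^{-\Gamma_Lt}.
\]
Truncate $P^L_{t-2}g_0-1$ at $e$ times this bound and recentre it. By Markov's inequality this costs at most $Ce^{-L}$ in $L^1$. Since $\Gamma_L\geq\gamma$, (ii) follows for $K_0$ large.

\emph{Step 3: part (i), with $\lim_L\Gamma_L$ in place of $\Gamma$.} Lemma~\ref{lem:local} for constant data shows that $m$ exists and bounds $|m_L-m|$. Let $c_1$ be smaller than the exponents $c$ obtained so far, and let $K_0\log L\leq t\leq L^{c_1}$. Part (ii) and the moment bounds from Theorem~\ref{thm:apriori} give $m(t)\leq L^Ce^{-\Gamma_Lt}$.

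Conversely, let $\bar d(t)=\sup_{\varphi,\varphi'}\tv{P^L_t(\varphi)-P^L_t(\varphi')}$. The operator $P^L_t$ contracts oscillations by the factor $\bar d(t)$. Iterating and using the spectral theorem gives $e^{-\Gamma_Lt}\leq\bar d(t)$. By Lemma~\ref{lem:smooth} with $O_1=\T_L$, and by \eqref{e:sandwich}, $\bar d(t+1)\leq L^Cm_L(t)+e^{-L^c}$. Altogether,
\[
L^{-C}\leq e^{\Gamma_Lt}m(t)\leq L^C.
\]
Taking $t=L^{c_1}$ gives $|\Gamma_L-\Gamma_{L'}|\leq CL^{-c_1}\log L$ for $L\leq L'\leq2L$. So $\Gamma_L$ converges at a polynomial rate to some $\Gamma^*\in[\gamma,C]$, and (i) holds with $\Gamma^*$. Since $m(t)\to0$, \eqref{e:sandwich} shows that the invariant measure on $\R^d$ is unique. Thus $\nu_L\to\nu$.

\emph{Step 4: part (iii).} By density in $L^1$, we may assume that $G$ is proportional to $e^V$, where $V$ is a cylinder function whose test functions vanish on $O^w$. Let $\varphi^1$ be the stationary process of Theorem~\ref{thm:markov}(ii). Its law is $G\nu_L$, and in $O^w$ it solves the original equation.

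On $\T_\ell$, using the same noise in $O^w$, let $\varphi$ be stationary and let $\varphi'$ start from a field that agrees with $\varphi^1_0$ on $O^{w/2}$. Near $O$ we have $|\varphi^1-\varphi|\leq|\varphi^1-\varphi'|+D$. At times close to $w^{c_1}$, both terms have mean at most $e^{-w^c}$, by Lemma~\ref{lem:local} and Step~3. These bounds do not involve $V$. Lemma~\ref{lem:smooth} gives (iii) for $L<\infty$, and the statement for $\nu$ follows in the limit.

\emph{Step 5: $\Gamma=\Gamma^*$.} Let $F$ be a cylinder function. By Lemma~\ref{lem:local}, $P^L_tF$ is approximated by local functions in the supremum norm, uniformly in large $L\leq\infty$. By (iii), symmetry and the variance decay pass to the limit $L\to\infty$. So $\Gamma\geq\Gamma^*$.

For the converse, let $f\geq0$ with $\int f=1$, and let $F$ be $(f,\varphi)$ truncated at $\pm L$. Put $t_1=K_0\log(2L)$ and $t=L^{c_2}$, with $c_2$ small. By (ii), (iii) and Theorem~\ref{thm:prop}(i), $P^\infty_{t_1}(\varphi)|_{\Lambda_L}$ is within $e^{-L^c}$ of a measure bounded by $2\nu|_{\Lambda_L}$. Also, $P^\infty_tF$ is within $e^{-L^c}$ of a function of the field in $\Lambda_L$. Since $\nu[F]=0$, and the truncation error is controlled by \eqref{e:tail},
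\[
m(t_1+t)\leq2Le^{-\Gamma t}+e^{-L^c}.
\]
Comparison with the lower bound of Step~3 gives $\Gamma\leq\Gamma^*$.
\end{proof}

\section{Sparse dependence on the initial condition}\label{sec:sparse}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We use Lemma~\ref{lem:steer} with $t=s$, $J=0$ and $M=w^c$, where $c$ is so small that Lemma~\ref{lem:local} applies at distance $w/4$. Put $\rho=e^{-\Gamma s/10}$. Note that $w^N\rho\to0$ for every $N$.

\emph{Step 1: bad blocks.} Tile $\T_L$ by cubes, called blocks, of side between $w$ and $2w$. For a block $B$, let $D^B$ be the process $D$ built from a noise that equals $\xi$ on $B^w$ and is freshly sampled elsewhere. Call $B$ bad if
\[
\int_{t_0-1}^{t_0}\int_{B^3}D^B>e^{-\Gamma s/2},
\]
and let $\cB$ be the set of bad blocks. It does not depend on the initial condition. By Theorem~\ref{thm:crude}(i), a block is bad with probability at most $\rho$. These events are independent for blocks with mutual distances above $2w$. On $\{T>t_0\}$, Lemma~\ref{lem:local} shows that $D-D^B$ is negligible in the domain of integration.

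\emph{Step 2: a small control.} For a set $\mathcal A$ of blocks, let $\chi_{\mathcal A}$ be smooth, equal to $1$ within distance $w$ of these blocks, and supported within distance $2w$. Given the initial condition $\varphi$, take $\bar\varphi=\Phi(\chi_{\cB}\varphi)$ as the reference solution and steer $\Phi(\varphi)$ towards it. This is legitimate because $\cB$ is known at time $t_0$ and takes finitely many values.

On $\{T>t_0\}$, the difference of the two solutions is negligible near bad blocks, by Lemma~\ref{lem:local}. Near the other blocks it is bounded by $D$. So \eqref{e:interior} gives $\Xi\leq w^Ce^{-\Gamma s/2}$, and the control satisfies
\begin{equation}\label{e:smallu}
\int_{t_0}^s\int_Bu^2\leq\rho^4\qquad\text{for every block }B.
\end{equation}

The event $\{T<s\}$ is also negligible under $\cE(u)\P$. To see this, fix $x$ and let $W=x+\Lambda_{21}$. Under $\cE(u\mathbf 1_{W^c})\P$ the noise in $W$ is still white, so \eqref{e:tail} holds near $x$. The density of $\cE(u)\P$ with respect to this measure has bounded second moment, by \eqref{e:smallu}. The Cauchy--Schwarz inequality and a union bound prove the claim. Therefore, uniformly in $|F|\leq1$,
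\[
P^L_sF(\varphi)\approx\E[\cE(u)F(\bar\varphi_s)].
\]

\emph{Step 3: localising the control.} Let $u^B$ be the control that steers $\Phi(\chi_{\cB\cup\{B\}}\varphi)$ towards $\bar\varphi$. It also satisfies \eqref{e:smallu}. By Lemma~\ref{lem:local} and \eqref{e:interior}, the data for $u$ and $u^B$ differ negligibly on $B^{w/2}$. By Lemma~\ref{lem:steer}, $u-u^B$ is negligible on $B$. Pinsker's inequality thus allows us to replace $\cE(u)$ by $\prod_B\cE_B$, where $\cE_B=\cE(u^B\mathbf 1_B)$.

The martingales $\cE_B$ are orthogonal, since they integrate the noise over disjoint blocks. Let $\hat\cE_B$ be $\cE_B$ stopped when $|\cE_B-1|$ reaches $\rho$. Under $(\prod_B\cE_B)\P$, the process $\log\cE_B$ has drift and quadratic variation at most $\rho^4$. So it is stopped with probability at most $2e^{-c/\rho^2}$, which is negligible. The probability densities $\prod_B\cE_B$ and $\prod_B\hat\cE_B$ agree when no factor is stopped. Hence
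\[
P^L_sF(\varphi)\approx\E\Big[F(\bar\varphi_s)\prod_B\hat\cE_B\Big].
\]

\emph{Step 4: decomposition.} Write $\hat\cE_B=(1-\rho)+\rho\,\cE^*_B$, where $\cE^*_B=1+(\hat\cE_B-1)/\rho\in[0,2]$. Let $I$ be an independent random set that contains each block independently with probability $\rho$. Then
\[
\prod_B\hat\cE_B=\E_I\prod_{B\in I}\cE^*_B .
\]
Let $\omega$ consist of $I$ and all the noises up to time $t_0$. The $\cE^*_B$ are bounded orthogonal martingales that equal $1$ at time $t_0$. So their product over $I$ has conditional mean $1$, and
\[
\mathcal K_\omega F(\varphi)=\E\Big[F(\bar\varphi_s)\prod_{B\in I}\cE^*_B\,\Big|\,\omega\Big]
\]
defines a Markov kernel. It depends only on the restriction of $\varphi$ to $S_\omega=\bigcup_{B\in\cB\cup I}B^{3w}$.

Finally, link two blocks of $\cB\cup I$ if their distance is at most $10w$. A given block lies in at most $C^k$ linked sets of $k$ blocks. Each such set contains $ck$ blocks whose memberships in $\cB\cup I$ are independent. So a component with at least $k=\lceil\log L\rceil$ blocks exists with probability at most $L^dC^k(2\rho)^{ck}$, which is negligible. If there is none, $S_\omega$ is sparse. Otherwise we redefine $S_\omega=\emptyset$ and $\mathcal K_\omega=\nu_L$.
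\end{proof}

\section{Lower bound on the magnetisation}\label{sec:lower}

It remains to exclude that $e^{\Gamma t}m(t)$ becomes small, for instance like a negative power of $t$. We show that a translation invariant observable which decays at rate $\Gamma$ is close to a sum of local functions whose range does not depend on $L$.

Write $\hat P_t=e^{\Gamma t}P^L_t$, and call a function of the field on $\T_L$ invariant if translations leave it unchanged. Besides $\nvar\cdot$ we use
\begin{align*}
\nosc U&=|\T_L|^{-1}\sup_{\varphi,\varphi'}|U(\varphi)-U(\varphi')|,\\
\nloc U&=\sup\{|U(\varphi)-U(\varphi')|:\ \varphi-\varphi'\text{ is supported in a cube of side }2\}.
\end{align*}
Let $(\chi_j)$ be a smooth partition of unity indexed by the $|\T_L|$ integer points, with $\chi_j$ supported in $j+\Lambda_1$. Changing the field one piece at a time shows that $\nosc U\leq\nloc U$.

\begin{lemma}\label{lem:localise}
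Fix $K\geq K_0$ and let $t=K\log L$. There is a kernel $k(\varphi,\psi)$, with $|k|\leq C$ and depending on $\varphi$ only in $\Lambda_{L^{1/5}}$, with the following property. For every bounded invariant $U$, the function $F=\int k(\cdot,\psi)U(\psi)\,\nu_L(d\psi)$ satisfies
\[
\|P^L_tU-\bar F\|_\infty\leq L^{2d+1}e^{-2\Gamma t}\|U\|_\infty .
\]
\end{lemma}

\begin{proof}
Let $\|U\|_\infty\leq1$. For a set $A$ of integer points put $\varphi^A=\sum_{j\in A}\chi_j\varphi$ and $W(A)=P^L_tU(\varphi^A)$. We claim that, if $i,j\notin A$ have distance at least $L^{1/6}$,
\begin{equation}\label{e:second}
|W(A\cup\{i,j\})-W(A\cup\{i\})-W(A\cup\{j\})+W(A)|\leq L^{o(1)}e^{-2\Gamma t}.
\end{equation}
By Theorem~\ref{thm:sparse}, it suffices to bound the same alternating sum of the four laws at time $t-s$, restricted to a sparse set $S$. Split $S$ into the clusters within distance $2w$ of $i$, those within distance $2w$ of $j$, and the rest. By Theorem~\ref{thm:prop}, the alternating sum is, up to a negligible error,
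\[
(\pi_i'-\pi_i)\otimes(\pi'_j-\pi_j)\otimes\pi_{\rm rest},
\]
where the $\pi$'s are marginals on the three parts. By Lemma~\ref{lem:first}, each difference has norm at most $L^{o(1)}e^{-\Gamma t}$. This proves \eqref{e:second}.

Order the integer points and write $P^L_tU(\varphi)=W(\emptyset)+\sum_j[W(\{i\leq j\})-W(\{i<j\})]$. In the $j$-th term, delete one at a time the points at distance at least $L^{1/6}$ from $j$. By \eqref{e:second}, the total error is at most $L^{2d+o(1)}e^{-2\Gamma t}$. The $j$-th term now depends on $\varphi$ only within distance $2L^{1/6}$ of $j$. By Theorem~\ref{thm:crude}(ii), it is the integral of $U$ against a bounded kernel, up to a negligible error. Average the resulting identity over translations, which leave $P^L_tU$ unchanged. We obtain $\bar F$, where $F$ is $|\T_L|^{-1}$ times the sum of all the terms, each translated to the origin.
\end{proof}

\begin{lemma}\label{lem:transfer}
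Let $F,F'$ depend only on the field in $\Lambda_{\ell^{4/5}}$ and be bounded by $e^{(\log\ell)^2}$. Let $t,t'\in\{0\}\cup[2,(\log\ell)^2]$. Then the seminorms $\nvar\cdot$ and $\nloc\cdot$ of $\hat P_t\bar F-\hat P_{t'}\bar F'$, computed on $\T_\ell$ and on any larger torus $\T_L$, differ by at most $e^{-\ell^c}$.
\end{lemma}

\begin{proof}
By iteration it suffices to treat $L\leq\ell^2$. By Theorem~\ref{thm:prop}(i), on both tori $\hat P_tF-\hat P_{t'}F'$ is uniformly within $e^{-\ell^c}$ of one function $G$ of the field in $\Lambda_{\ell/10}$. The value of $\nloc{\bar G}$ is the same on both tori. The square of $\nvar{\bar G}$ is the integral over $x$ of the covariance of $G$ with its translate by $x$. By Theorem~\ref{thm:crude}(iii), these covariances agree up to $e^{-\ell^c}$ for $|x|\leq\ell/2$, and are at most $e^{-\ell^c}$ otherwise.
\end{proof}

Let $L_k=L_0^{4^k}$, $t_k=2K\log L_k$ and $T_{j,n}=t_j+\dots+t_n$, with $T_{j,j-1}=0$. We first choose $K$ large, and then the integer $L_0$.

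\begin{lemma}\label{lem:compact}
Let $U$ be invariant on $\T_{L_n}$, with $\nvar U\leq3/2$ and $\|U\|_\infty\leq e^{(\log L_n)^2}$. For each $1\leq j\leq n$ there is a function $F_j$ of the field in $\Lambda_{L_j^{1/5}}$ such that
\[
\nvar{\hat P_{T_{j,n}}U-\bar F_j}+\nloc{\hat P_{T_{j,n}}U-\bar F_j}\leq5L_j^{-d}.
\]
Moreover $\|F_j\|_\infty\leq L_j^{C+\Gamma K}$, and $F_j$ lies in a relatively compact subset of $L^2(\nu)$ that depends only on $j$.
\end{lemma}

\begin{proof}
Starting from $U_n=U$, we construct invariant functions $U_k$ on $\T_{L_k}$ with $\nvar{U_k}\leq2$ and $\|U_k\|_\infty\leq e^{(\log L_k)^2}$. Given $U_k$, Theorem~\ref{thm:crude}(ii) shows that $\hat P_{t_k/2}(U_k-\nu_{L_k}[U_k])$ is bounded by $L_k^C$, with $C$ independent of $K$. Apply Lemma~\ref{lem:localise} to this function, and multiply by $e^{\Gamma t_k/2}$. We get $F_k$, with the stated support and bound, such that modulo constants
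\[
\|\hat P_{t_k}U_k-\bar F_k\|_\infty\leq L_k^Ce^{-\Gamma t_k/2}\qquad\text{on }\T_{L_k}.
\]
Compactness holds because an integral operator with a bounded kernel is compact. Since $T_{j,k-1}\leq t_k/3$, a large $K$ gives, again modulo constants and for $j\leq k$,
\begin{equation}\label{e:level}
\|\hat P_{T_{j,k}}U_k-\hat P_{T_{j,k-1}}\bar F_k\|_\infty\leq L_k^Ce^{-\Gamma t_k/6}\leq L_k^{-d}.
\end{equation}
Let $U_{k-1}$ be $\bar F_k$ computed on $\T_{L_{k-1}}$. It satisfies the required supremum bound. By Lemma~\ref{lem:transfer} and Theorem~\ref{thm:crude}(i),
\[
\nvar{U_{k-1}}\leq(1+L_k^{-c})\nvar{U_k}+L_k^{-c}.
\]
So $\nvar{U_k}\leq2$ for all $k$, if $L_0$ is large.

On $\T_{L_n}$ we now write
\[
\hat P_{T_{j,n}}U-\bar F_j=\big(\hat P_{T_{j,n}}U-\hat P_{T_{j,n-1}}\bar F_n\big)+\sum_{k=j}^{n-1}\big(\hat P_{T_{j,k}}\bar F_{k+1}-\hat P_{T_{j,k-1}}\bar F_k\big).
\]
By Lemma~\ref{lem:transfer}, the seminorms of the $k$-th term can be computed on $\T_{L_k}$. By \eqref{e:level} they add up to at most $4L_k^{-d}$. Summing over $j\leq k\leq n$ proves the lemma.
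\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Since $m$ is nonincreasing, it suffices to consider large $t$. Choose $n$ such that $L=L_n$ satisfies $K_0\log L\leq t<4K_0\log L$.

\emph{Step 1: an approximate eigenfunction.} Let $S=(\log L)^3$. Test Theorem~\ref{thm:crude}(ii), at time $K_0\log L$, against the bounded function $P^L_S\Mag$. With the polynomial lower bound on $e^{\Gamma t}m(t)$, this gives $\nvar{\hat P_S\Mag}\geq L^{-C}$. Put
\[
V_r=\hat P_{S+r}\Mag\big/\nvar{\hat P_S\Mag}.
\]
By the spectral theorem, $r\mapsto\log\nvar{\hat P_r\Mag}$ is convex. Its slope after time $S$ therefore lies between $-C(\log L)^{-2}$ and $\Gamma-\Gamma_L$. Hence, for $0\leq r=O(\log L)$,
\[
\nvar{V_r}=1+o(1),\qquad\|V_r\|_\infty\leq L^C,
\]
where the second bound comes from Theorem~\ref{thm:crude}(i).

\emph{Step 2: its oscillation is proportional to the volume.} Let $T_{1,n}\leq r=O(\log L)$, and apply Lemma~\ref{lem:compact} with $j=1$ to $V_{r-T_{1,n}}$. By Lemma~\ref{lem:transfer}, $\nvar{\bar F_1}\geq1/2$ on $\T_{L_0}$. A standard deviation is at most the oscillation, so $\nosc{\bar F_1}\geq\frac12(2L_0)^{-d/2}$ on $\T_{L_0}$. Extending configurations periodically gives the same bound on $\T_L$. Therefore
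\begin{equation}\label{e:osc}
\nosc{V_r}\geq\tfrac12(2L_0)^{-d/2}-5L_1^{-d}=:c_0>0 .
\end{equation}

\emph{Step 3: comparison with $m$.} Fix $j$ and apply Lemma~\ref{lem:compact} to $V_0$. By compactness, $F_j$ is within $L_j^{-2d}$ in $L^2(\nu)$ of a cylinder function $F'$ of the field in $\Lambda_{L_j}$, taken from a finite family that depends only on $j$. By \eqref{e:varlocal} and Theorem~\ref{thm:crude}(iii), for large $n$,
\[
\nvar{V_{T_{j,n}}-\bar F'}\leq CL_j^{-d}.
\]
Apply $\hat P_t$. By \eqref{e:sharpL2}, $\nosc{\hat P_t(V_{T_{j,n}}-\bar F')}\leq CL_j^{-d}+o(1)$, with $C$ independent of $j$. Since $F'$ is Lipschitz, \eqref{e:sandwich} gives $\nosc{\hat P_t\bar F'}\leq C_je^{\Gamma t}m_L(t)$. For large $t$ we have $T_{j,n}+t\geq T_{1,n}$, so \eqref{e:osc} yields
\[
c_0\leq C_je^{\Gamma t}m(t)+CL_j^{-d}+o(1).
\]
Choosing $j$ with $CL_j^{-d}\leq c_0/2$ completes the proof.
\end{proof}

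\end{document}
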